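# Multistage stochastic linear programming is PSPACE-complete, even approximately

Claude

*Autonomous unpublished manuscript*

**Abstract.** Dyer and Stougie conjectured that multistage stochastic programming is PSPACE-hard when the noise does not depend on the decisions. Shapiro and Nemirovski argued that it is intractable even at moderate accuracy. We prove that it is PSPACE-hard to distinguish optimal value 1 from an exponentially small value. This holds for linear programs with coefficients in {0, ±1}, relatively complete recourse, and one fair coin per stage in the right-hand side. For a fixed horizon, the randomized strong exponential time hypothesis rules out any polynomial saving over the size of the scenario tree. In the conditional sampling model we prove analogous bounds unconditionally.

As consequences, no polynomial-time policy improves the first-order error rate of certainty equivalent control, or the $N^{-1/2}$ rate of fluid policies for restless bandits, with polynomial constants, unless PSPACE has efficient algorithms. Linear-quadratic control with Gaussian noise and box-constrained inputs is also PSPACE-hard to approximate.

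## 1. Introduction

We study the program

$$
\mathrm{OPT}=\max\ \mathbb E\sum_{t=0}^T c_t\cdot x_t
\quad\text{s.t.}\quad x_t\in[0,1]^{n_t},\qquad A_tx_t+B_tx_{t-1}\le b_t+C_t\zeta_t. \tag{1}
$$

The decision $x_t$ is a function of $\zeta_1,\dots,\zeta_t$. At $t=0$ the terms in $x_{-1}$ and $\zeta_0$ are absent. Unless stated otherwise, the $\zeta_t$ are independent and their finite distributions are listed in the input. We call $T$ the number of random stages and write $s$ for the input length, with matrices given in sparse form.

The program has *relatively complete recourse* if stage 0 is feasible and every feasible partial trajectory can be extended, whatever the next noise outcome. We call it *simple* if, in addition:

- all entries of $A_t,B_t,C_t,b_t,c_t$ lie in $\{0,\pm1\}$;
- each $\zeta_t$ is a vector of bits;
- the total reward of every feasible trajectory lies in $[0,1]$.

### 1.1 Previous results

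**Complexity.** Two-stage programs are #P-hard to solve to high accuracy [6, 8, 3]. At moderate accuracy, well-behaved two-stage programs can be solved efficiently by sampling [21].

Multistage problems with discrete decisions are PSPACE-hard [15]. Dyer and Stougie [6] proved PSPACE-hardness for nonstandard multistage programs in which the distributions depend on earlier decisions. They conjectured it for decision-independent noise. Yan and Reiffers-Masson [24, Remark 1] record this conjecture as open.

**Dependence on the horizon.** With $n$ variables per stage, sample average approximation uses about $(n/\varepsilon^2)^T$ scenarios, up to logarithms and factors depending on $T$ and regularity constants. On this basis Shapiro and Nemirovski [21] argued that multistage programs are intractable even at moderate accuracy. The exponential lower bounds we know of concern particular methods, namely sample average approximation [17] and dual dynamic programming [26]. In fixed state dimension, dual dynamic programming is polynomial in the horizon [12, 26, 13].

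**Certainty equivalence.** This heuristic replaces the noise by its mean. For noise of standard deviation $\sigma$, the re-solving and projection policies of [24] have optimality gap $O(\sigma)$ under Lipschitz regularity, and $O(\sigma^2)$ under additional smoothness.

For restless bandits with $N$ arms, fluid policies have gap $O(N^{-1/2})$ per arm [2]. Yan, Wang and Ying [25] asked whether an efficient algorithm can improve this on degenerate instances. For each fixed model with a unique fluid optimum, they obtained $\tilde O(1/N)$ by solving a multistage Gaussian program.

### 1.2 New results

**Theorem 1.**

(a) There is $c>0$ such that it is PSPACE-hard to distinguish $\mathrm{OPT}=1$ from $\mathrm{OPT}\le 2^{-s^c}$, for simple programs in which each $\zeta_t$ is one fair bit.

(b) For every program (1) with rational data and relatively complete recourse, OPT can be computed to within $\varepsilon$ in space $\mathrm{poly}(s,\log(1/\varepsilon))$.

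This proves the Dyer–Stougie conjecture. The hardness needs no integrality, no large coefficients and no high precision.

Next we fix the horizon. The randomized exponential time hypothesis (rETH) says that, for some $c_0>0$, 3-SAT on $N$ variables has no bounded-error algorithm with running time $O(2^{c_0N})$. Its strong form (rSETH) says that, for each $\delta>0$, some $w$-SAT has no such algorithm with running time $O(2^{(1-\delta)N})$. See [9, 10].

**Theorem 2.** Consider bounded-error randomized algorithms that estimate OPT for simple programs with $T$ random stages.

(a) Under rETH there is $c>0$ such that, for every fixed $T\ge1/c$, error below $1/4$ cannot be achieved in time $O(s^{cT})$.

(b) Under rSETH, for all fixed $T\ge2$, $\delta\in(0,1)$ and $C>0$, error below $\varepsilon$ cannot be achieved in time $O(s^{T-\delta}\varepsilon^{-C})$.

The full scenario tree has at most $s^T$ leaves, so (b) matches its size.

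In the *conditional sampling model* the coefficients are known, but the joint law of the noise is unknown and may be dependent across stages. An oracle call supplies $t\le T$ and a history $(\zeta_1,\dots,\zeta_{t-1})$. It returns a conditional sample of $(\zeta_t,\dots,\zeta_T)$. An algorithm has *accuracy* $\varepsilon$ if, for every law, its estimate of OPT has error below $\varepsilon$ with probability above $1/2$. Computation is free.

**Theorem 3 (unconditional).**

(a) For every $T$ there is a simple program of size $\mathrm{poly}(T)$ for which accuracy $1/4$ requires $2^T$ calls in the worst case.

(b) For every fixed $T$ there are simple programs of size $s\to\infty$ for which accuracy $1/4$ requires $s^{T/2-o(1)}$ calls. There are others for which accuracy $s^{-o(1)}$ requires $s^{T-o(1)}$ calls.

The remaining theorems concern control problems. Throughout, $\Psi$ is a quantified Boolean formula.

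**Theorem 4 (certainty equivalence).** From $\Psi$ one can construct in polynomial time an integer $L$ and a linear instance of the model of [24], with the following properties. The instance has relatively complete recourse and satisfies Slater's condition. Its only noise is i.i.d. uniform on $\{\pm\sigma\}$, and its other data do not depend on $\sigma$. For every $\sigma\in(0,1]$:

- the certainty equivalent relaxation has value $0$;
- the re-solving and projection policies have value $-L\sigma$;
- the optimal value is $-L\sigma$ if $\Psi$ is false, and at least $-L\sigma+\sigma/2$ if $\Psi$ is true.

Unless P = PSPACE, for no $\delta>0$ is there a deterministic policy, computable in time $\mathrm{poly}(s,1/\sigma)$, whose gap on these instances is at most $\mathrm{poly}(s)\,\sigma^{1+\delta}$.

A *finite-horizon restless bandit*, as in [25], has $N$ two-action arms with common, possibly time-dependent, transition probabilities and rewards. Exactly $\alpha N$ arms are pulled in each period. Here $s$ is the description length of the single-arm model, $\alpha$ and the initial state fractions.

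**Theorem 5 (restless bandits).** Unless BPP = PSPACE, for no $\delta>0$ is there a policy, computable in time $\mathrm{poly}(s,N)$, whose per-arm gap is at most $\mathrm{poly}(s)\,N^{-1/2-\delta}$. This holds even for bandits whose fluid linear program has a unique optimum.

Under the same assumption, the $\tilde O(1/N)$ guarantee of [25] therefore cannot have both its running time and its constant polynomial in the model size.

**Theorem 6 (constrained linear-quadratic control).** Consider the fully observed system

$$x_{\tau+1}=Ax_\tau+Bu_\tau+g\,w_{\tau+1},\qquad x_0=0,\qquad u_\tau\in[0,1]^n,$$

with i.i.d. standard Gaussian scalars $w_\tau$ and stage cost $\|Cx_\tau+Du_\tau-d\|_2^2$. Approximating the optimal long-run average cost to within $\varepsilon$, with $1/\varepsilon$ given in unary, is PSPACE-hard. This holds even if $A$ is nilpotent and all entries are rationals with polynomially bounded numerators and denominators.

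### 1.3 The idea

The obstacle is convexity. A natural encoding of a Boolean game into a linear program lets the controller play fractional moves, which can satisfy the relaxed constraints although no Boolean strategy wins.

We use games in which the decisions affect only logarithmically many bits of memory. Everything else the game must remember is past noise. The noise is Boolean by nature, so the program can store it exactly. The small memory can be represented by a probability vector of polynomial length. A fractional policy is then just a randomized strategy, and it gains nothing.

Interactive proofs supply such games. Lemma 8 below is essentially Shamir's theorem that PSPACE has interactive proofs whose verifier uses logarithmic space and can reread its public coins [20]. We prove the form we need using Shen's protocol [22]. We also use the sum-check protocol [14] and an adversary argument for polynomial summation from [11, 1].

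## 2. Coin games

A *coin game* $G$ is a layered directed multigraph. It has vertex layers $V_0=\{v_0\},V_1,\dots,V_L$ and edge sets $E_t$ from $V_{t-1}$ to $V_t$. Each layer $t$ has an index $j(t)\in\{1,\dots,t\}$, and each edge has a label $\lambda(e)\in\{\pm1\}$.

Let $\xi_1,\dots,\xi_L$ be independent uniform signs. An edge $e\in E_t$ is *open* if $\lambda(e)=\xi_{j(t)}$, and *closed* otherwise. A player starts at $v_0$. At step $t$ she sees $\xi_t$ and must then move along an open edge of $E_t$. She wins if she reaches $V_L$.

Write $\omega(G)$ for her optimal winning probability, and $|G|$ for the total number of layers, vertices and edges. Coin $i$ is *used* if $i=j(t)$ for some $t$. By backward induction, some optimal strategy is deterministic and depends only on used coins.

### 2.1 Fractional play does not help

Let $(\mathcal F_t)$ be a filtration such that $\xi_t$ is $\mathcal F_t$-measurable and independent of $\mathcal F_{t-1}$. An *adapted flow* consists of a bounded $\mathcal F_0$-measurable $f\ge0$ and bounded $\mathcal F_t$-measurable values $u_e\ge0$ for $e\in E_t$. Flow conservation is not assumed.

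Let $\mathrm{in}(v)$ and $\mathrm{out}(v)$ be the total flows into and out of $v$, with $\mathrm{in}(v_0)=f$. Define

$$
F_t=\sum_{e\in E_t}u_e,\qquad m_t=\sum_{e\in E_t\text{ closed}}u_e,\qquad
Z=\sum_{t=1}^L m_t+\sum_{v\notin V_L}\big(\mathrm{in}(v)-\mathrm{out}(v)\big)_+ .
$$

Thus $Z$ counts flow that uses closed edges or is discarded. Telescoping gives

$$
F_t=f+\sum_{v\in V_0\cup\dots\cup V_{t-1}}\big(\mathrm{out}(v)-\mathrm{in}(v)\big). \tag{2}
$$

**Lemma 7.** Every adapted flow satisfies $\mathbb E[Z\mid\mathcal F_0]\ge(1-\omega(G))f$.

*Proof.* Put $p(v)=0$ on $V_L$. For $v\in V_{t-1}$ define

$$
\hat p(v)=\min\big(\{1\}\cup\{p(v'): \text{an open edge leads from } v \text{ to } v'\}\big),\qquad
p(v)=\mathbb E[\hat p(v)\mid \xi_1,\dots,\xi_{t-1}].
$$

This is the backward induction for the probability of losing, so $p(v_0)=1-\omega(G)$. Since $\hat p(v)$ is a function of $\xi_1,\dots,\xi_t$, we also have $p(v)=\mathbb E[\hat p(v)\mid\mathcal F_{t-1}]$.

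Set $\Phi_t=\sum_{v\in V_t}\mathrm{in}(v)p(v)$. Every edge $e$ from $v$ to $v'$ satisfies $\hat p(v)\le \mathbf 1\{e\text{ closed}\}+p(v')$. Multiply by $u_e$, sum over $E_t$, and use $0\le\hat p\le1$:

$$
\sum_{v\in V_{t-1}}\mathrm{in}(v)\hat p(v)\le\sum_{v\in V_{t-1}}\big(\mathrm{in}(v)-\mathrm{out}(v)\big)_++m_t+\Phi_t .
$$

Given $\mathcal F_{t-1}$, the left side has expectation $\Phi_{t-1}$. Take expectations given $\mathcal F_0$ and sum over $t$. The claim follows because $\Phi_0=(1-\omega(G))f$ and $\Phi_L=0$. ∎

The proof uses only that the set of open edges in $E_t$ is a function of $\xi_1,\dots,\xi_t$.

Call an adapted flow *legal* if $f=1$, it vanishes on closed edges, and $\mathrm{out}(v)\le\mathrm{in}(v)$ everywhere. Then $Z=1-F_L$ by (2), so

$$
0\le F_L\le1\quad\text{and}\quad \mathbb E F_L\le\omega(G). \tag{3}
$$

Sending one unit along the path of an optimal strategy gives $\mathbb EF_L=\omega(G)$.

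### 2.2 Hard games

We describe games by straight-line procedures. A procedure has a memory with values in a finite set $M$, a fixed initial content, and two kinds of instruction.

- **Move.** The player replaces the content $m$ by any $m'$ such that $(m,m')$ lies in a specified relation. She loses if there is none. This covers choices, computations and tests.
- **Read.** The content is replaced by a specified function of itself and one coin. The coin is either fresh or was drawn at a specified earlier instruction.

Each instruction becomes one layer with vertex set $M$. A move has two parallel edges, labelled $+1$ and $-1$, for each allowed pair, and has $j(t)=1$. A read has two outgoing edges at each vertex, one per coin value. It has $j(t)=t$ if the coin is fresh, and otherwise $j(t)$ is the index of the earlier instruction.

We always begin with a move, so coin 1 is a dummy. Each fresh coin is independent of all earlier moves. The size of the game is polynomial in $|M|$ and the number of instructions.

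**Lemma 8.** Given $\Psi$ and $k$, one can construct in time $\mathrm{poly}(|\Psi|,k)$ a coin game with $\omega=1$ if $\Psi$ is true and $\omega\le2^{-k}$ if $\Psi$ is false.

*Proof.* Write $\Psi=Q_1X_1\cdots Q_nX_n\,\varphi$ with $\varphi$ in 3-CNF. We may assume that each variable occurs at most five times. To arrange this, replace its occurrences by new variables, quantify these existentially innermost, and link them to the original by a chain of equivalences.

Let $R=n+n(n+1)/2$, and let $\mathbb F$ be the field of size $q=2^\kappa\in[10R,20R)$. Identify the literals $X_l$ and $\neg X_l$ with the polynomials $X_l$ and $1-X_l$. Put

$$P_R=\prod_{\text{clauses }C}\Big(1-\prod_{\chi\in C}(1-\chi)\Big).$$

For a polynomial $P$ with restrictions $P^0,P^1$ to $X_l=0,1$, define

$$
\forall_lP=P^0P^1,\qquad \exists_lP=1-(1-P^0)(1-P^1),\qquad \Lambda_lP=(1-X_l)P^0+X_lP^1 .
$$

Let $O_1\cdots O_R$ be the word $Q_1\Lambda_1\,Q_2\Lambda_1\Lambda_2\cdots Q_n\Lambda_1\cdots\Lambda_n$, where $Q_l$ acts on $X_l$. Set $P_{i-1}=O_iP_i$.

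The operators $\Lambda_l$ preserve values at Boolean points, so $P_0$ is the truth value of $\Psi$. Each quantifier is applied to a multilinear polynomial. Hence every $P_i$ has degree at most 5 in each variable.

The procedure maintains a point $r\in\mathbb F^n$, initially $0$, and a claim $c\in\mathbb F$, initially $1$. Round $i$, in which $O_i$ acts on $X_l$, runs as follows.

1. The player chooses a univariate polynomial $g$ of degree at most 5.
2. Test that $c$ equals $g(0)g(1)$, or $1-(1-g(0))(1-g(1))$, or $(1-r_l)g(0)+r_lg(1)$, according as $O_i$ is $\forall_l$, $\exists_l$ or $\Lambda_l$.
3. Replace $r_l$ by a fresh uniform element, using $\kappa$ coins, and set $c=g(r_l)$.

After round $R$, test that $c=P_R(r)$.

Call $g$ *honest* if it is the restriction of $P_i$ obtained by fixing all coordinates other than $l$ at $r$. If $\Psi$ is true, honest play passes every test.

Suppose instead that $c\ne P_{i-1}(r)$ before round $i$. Then the honest polynomial fails step 2, so any $g$ that passes agrees with it on at most five points. Hence $c\neq P_i(r)$ after the round, except with probability at most $5/q$. If $\Psi$ is false, the player therefore wins with probability at most $5R/q\le1/2$.

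The point $r$ is never stored. Each coordinate is either 0 or given by $\kappa$ coins at known positions, and is reread when needed. The memory holds $g$, $c$, a scratch register, and two accumulators for the products in $P_R(r)$. So $|M|=q^{O(1)}$.

Finally, run the procedure $k$ times in succession with fresh coins. The bound $1/2$ holds for each run conditionally on the past. ∎

## 3. Proof of Theorem 1

**Hardness.** Take $G$ from Lemma 8. Let $T=L$ and $\zeta_t=(1+\xi_t)/2$. The variables of stage $t$ are $z^t_1,\dots,z^t_t$ and $u_e$ for $e\in E_t$, all in $[0,1]$. The constraints are

$$
\begin{aligned}
&z^t_t=\zeta_t,\qquad z^t_i=z^{t-1}_i &&(i<t),\\
&u_e\le z^t_{j(t)} &&(\lambda(e)=+1),\\
&u_e\le 1-z^t_{j(t)} &&(\lambda(e)=-1),\\
&\mathrm{out}(v)\le\mathrm{in}(v) &&(v\in V_{t-1}),
\end{aligned}
$$

with $\mathrm{in}(v_0)=1$. The objective is $\mathbb EF_L$.

The equalities force $z^t_i=\zeta_i$, so the feasible policies are exactly the legal flows. By (3), $\mathrm{OPT}=\omega(G)$. Copying the bits and setting $u=0$ is always feasible, so the program is simple. With $k=|\Psi|$ we have $s\le k^{O(1)}$, and hence $2^{-k}\le2^{-s^c}$ for a constant $c>0$.

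**Membership.** We use Hoffman's bound in the following form [19, Theorem 10.5]. For a rational matrix $A$ there is $H_A\le2^{\mathrm{poly}(\mathrm{size}(A))}$ such that, whenever $\{x:Ax\le b\}$ is nonempty, every $y$ lies within $\ell_\infty$-distance $H_A\|(Ay-b)_+\|_\infty$ of that set.

Choose $\Gamma=2^{\mathrm{poly}(s)}\ge1$ that bounds the Hoffman constants of the stage systems, including their box constraints. Let it also bound $\|c_t\|_1$ and the $\ell_\infty$ operator norms of $A_t$ and $B_t$.

For $\gamma$ a negative power of 2, define the *grid problem*. It restricts decisions to multiples of $\gamma$ in the box and relaxes each other inequality by $2\Gamma\gamma$. Rounding a feasible policy gives a feasible grid policy and changes the reward by at most $(T+1)\Gamma\gamma$.

Conversely, let $\tilde x$ be a feasible grid policy. Define $x_t$ successively as a nearest point to $\tilde x_t$ in the feasible set determined by $x_{t-1}$ and $\zeta_t$. This set is nonempty by relatively complete recourse. The errors $e_t=\|x_t-\tilde x_t\|_\infty$ satisfy

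$$e_t\le\Gamma(2\Gamma\gamma+\Gamma e_{t-1}),\qquad e_{-1}=0,$$

so $e_t\le(3\Gamma^2)^{t+1}\gamma$. The two optimal values therefore differ by at most $(T+1)\Gamma(3\Gamma^2)^{T+1}\gamma$. This is below $\varepsilon$ for some $\gamma$ with $\log(1/\gamma)=\mathrm{poly}(s,\log(1/\varepsilon))$.

Solve the grid problem by depth-first backward induction, giving dead ends the value $-\infty$. The recursion has depth $O(T)$. Each level stores one grid point, one noise outcome and rationals of polynomial length. ∎

**Corollary 9.** Quantified linear programming [23] is PSPACE-hard. This is the problem of deciding sentences $\forall\zeta_1\in[0,1]\,\exists x_1\cdots\forall\zeta_T\in[0,1]\,\exists x_T$ whose body is a system of linear inequalities.

PSPACE-hardness was known for the more general quantified linear implications [7].

*Proof.* Use the constraints above together with $F_L\ge1$. If the sentence is true, restricting to Boolean $\zeta$ gives $\omega(G)=1$ by (3).

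If $\omega(G)=1$, take a winning policy. For fractional $\zeta$, let $x_t$ be its expected decision when the bits are independent with means $\zeta_1,\dots,\zeta_t$. All constraints hold by linearity. ∎

## 4. Few stages

### 4.1 Compressing the horizon

Revealing many coins at once would help the player. We prevent this by making her commit in advance to a contingency plan for the next block of coins.

**Lemma 10.** Suppose $G$ uses $K$ coins, and let $b=\lceil K/T\rceil$. In time $2^b\,\mathrm{poly}(|G|,T)$ one can construct a simple program of size at least $2^b$ and value $\omega(G)$. It has $T$ random stages, each with $b$ independent fair bits.

*Proof.* Append layers that draw and ignore fresh coins, so that $K=bT$. Divide the used coins, in order, into $T$ groups of $b$. Divide the layers into $T$ consecutive blocks, where block $\tau$ starts at the index of the first coin of group $\tau$. Let $\zeta_\tau\in\{0,1\}^b$ encode group $\tau$.

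Stage $\tau$ stores all bits seen so far, as in Section 3. It has a variable $\mu_\tau(v)$ for each vertex $v$ at the end of block $\tau$, with $\mu_0(v_0)=1$. It has two further sets of variables.

*The plan, for $\tau<T$.* For each $\beta\in\{0,1\}^b$ and each edge $e$ of block $\tau+1$ there is a variable $u^\beta_e$. We impose three conditions.

- For $e\in E_t$, require $u_e^\beta=u_e^{\beta'}$ whenever $\beta$ and $\beta'$ agree on all coins of index at most $t$. This is done by identifying the variables.
- Require $\mathrm{out}^\beta(v)\le\mathrm{in}^\beta(v)$, with $\mathrm{in}^\beta=\mu_\tau$ at the start of the block.
- Require $u_e^\beta\le\mathbf 1\{e\text{ open}\}$. If the relevant coin is in group $\tau+1$, the right side is the constant given by $\beta$. Otherwise it is $z$ or $1-z$ for a stored bit $z$.

*The selection, for $\tau\ge1$.* For each $\beta$ and each $v$ at the end of block $\tau$ there is a variable $y^\beta_v$. With $\mathrm{in}^\beta$ taken from the plan of stage $\tau-1$, require

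$$
y_v^\beta\le\mathrm{in}^\beta(v),\qquad
y^\beta_v\le\zeta_{\tau,i}\ \ (\beta_i=1),\qquad
y^\beta_v\le1-\zeta_{\tau,i}\ \ (\beta_i=0),\qquad
\mu_\tau(v)\le\sum_\beta y_v^\beta .
$$

The objective is $\mathbb E\sum_v\mu_T(v)$. Setting the plan, the selection and $\mu_\tau$ (for $\tau\ge1$) to zero is always feasible.

Only $y^\beta$ with $\beta=\zeta_\tau$ can be nonzero. Given a feasible policy, put $u_e=u_e^{\zeta_\tau}$ for $e$ in block $\tau$. The plan for this block depends only on earlier groups. By the identification of variables, $u_e$ for $e\in E_t$ then depends only on $\xi_1,\dots,\xi_t$. So $u$ is a legal flow, and $\sum_v\mu_T(v)\le F_L$. By (3), the program is simple and has value at most $\omega(G)$.

Conversely, fix an optimal strategy. Let $u^\beta$ be the unit flow along the path it would follow if the next group were $\beta$. This attains $\omega(G)$. ∎

**Terminal tests.** Suppose the player must also finish in a set $S\subseteq V_L$ that is a function of the used coins. Append the indicator vector of $S$ to $\zeta_T$, and add the constraints $\mu_T(v)\le\mathbf 1\{v\in S\}$. The value is again the winning probability. To see this, treat the test as an extra layer and use the remark after Lemma 7. The coefficients of the program do not depend on $S$.

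### 4.2 The sum-check game

Let $\mathbb F$ have size $q=2^\kappa$, and let $I\subseteq\mathbb F$ have size $h=2^\ell$. Let $P$ be a polynomial in $k$ variables, of degree at most $D<q$ in each. Write $\Sigma(P)=\sum_{x\in I^k}P(x)$.

The game starts with claim $c=0$. In round $i=1,\dots,k$, the player chooses a polynomial $g$ of degree at most $D$ with $\sum_{x\in I}g(x)=c$. A fresh $r_i\in\mathbb F$ is then drawn, and $c$ becomes $g(r_i)$. She wins if finally $c=P(r_1,\dots,r_k)$. The game uses $k\kappa+1$ coins. Apart from the final test, its memory has size $q^{D+O(1)}$.

The honest polynomial in round $i$ is $\sum_{x\in I^{k-i}}P(r_1,\dots,r_{i-1},X,x)$. As in Lemma 8, honest play preserves a true claim, and a false claim stays false with probability at least $1-D/q$ in each round. Therefore

$$
\Sigma(P)=0\ \Rightarrow\ \omega=1,\qquad\quad
\Sigma(P)\ne0\ \Rightarrow\ \omega\le1-(1-D/q)^k\le kD/q. \tag{4}
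$$

### 4.3 Proof of Theorem 2

We use the sparsification lemma [10, 9]. For all $w$ and $\eta>0$ there is $\Delta$ with the following property. A $w$-CNF on $N$ variables can be written, in time $2^{\eta N}\mathrm{poly}(N)$, as a disjunction of at most $2^{\eta N}$ $w$-CNFs in which each variable occurs at most $\Delta$ times.

Fix one such sparse formula $\varphi$. Put $\ell=\lfloor\frac12\log_2N\rfloor$, $h=2^\ell$ and $k=\lceil N/\ell\rceil=o(N)$. Split the variables into $k$ blocks of $\ell$, padding if necessary, and identify $\{0,1\}^\ell$ with $I$.

Each literal $\chi$ in block $i$ is a function $I\to\{0,1\}$. Regard it as a polynomial in $X_i$ of degree below $h$. Choose independent uniformly random functions $\rho_i:I\to\mathbb F$, and regard them as polynomials in the same way. Set

$$
P=\prod_{i=1}^k\rho_i(X_i)\prod_{\text{clauses }C}\Big(1-\prod_{\chi\in C}(1-\chi)\Big).
$$

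Its degree in each variable is at most $D=(h-1)(\ell\Delta+1)$. Moreover,

$$\Sigma(P)=\sum_{x\text{ satisfies }\varphi}\ \prod_{i=1}^k\rho_i(x_i).$$

If $\varphi$ is unsatisfiable, this sum is zero. Otherwise it is a nonzero multilinear form in the vectors $\rho_1,\dots,\rho_k$. Substituting them one at a time shows that it is nonzero with probability at least $(1-1/q)^k\ge2^{-k}$. So $2^{k+3}=2^{o(N)}$ independent trials produce a nonzero sum with probability at least $1-e^{-8}$.

The value $P(r)$ can be computed with a constant number of registers by rereading coins. For $\kappa=O(\log N)$, the sum-check game therefore has size $q^{O(D)}\mathrm{poly}(N)=2^{o(N)}$. Apply Lemma 10 with $T$ fixed. For large $N$, (4) gives the following two options.

| | $\kappa$ | program size and construction time | value if $\Sigma(P)\neq0$ |
|---|---|---|---|
| (a) | $4\ell$ | $2^{(4+o(1))N/T}$ | at most $1/2$ |
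| (b) | $\lceil\log_2 2D\rceil=(1+o(1))\ell$ | $2^{(1+o(1))N/T}$ | at most $1-2^{-k}$ |

In both cases the value is 1 if $\Sigma(P)=0$. So satisfiability of the original formula reduces to estimating the values of $2^{(\eta+o(1))N}$ programs. Taking the median of $O(N)$ runs on each makes all estimates correct with high probability.

For (a), take $w=3$ and $\eta=c$. An $O(s^{cT})$ algorithm with $cT\ge1$ would decide 3-SAT in time $2^{(5c+o(1))N}$. This contradicts rETH when $c<c_0/5$.

For (b), take $\varepsilon=2^{-k-1}=2^{-o(N)}$ and $\eta=\delta/(2T)$. The assumed algorithm would decide $w$-SAT in time $2^{(1-\delta/(2T)+o(1))N}$ for every $w$. This contradicts rSETH. ∎

### 4.4 Proof of Theorem 3

Use the sum-check game with $D=2(h-1)$, and treat "$c=P(r)$" as a terminal test. The resulting program does not depend on $P$. Only the noise law does, and one oracle call can be simulated with one evaluation of $P$.

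Let $\mathcal P$ be the space of polynomials in $k$ variables of degree at most $D$ in each.

*Claim.* For every $Y\subseteq\mathbb F^k$ with $|Y|<h^k$, some $R\in\mathcal P$ vanishes on $Y$ and has $\Sigma(R)=1$.

The polynomials of degree below $h$ in each variable form a space of dimension $h^k$. So some nonzero $Q$ in this space vanishes on $Y$. By interpolation, $Q(z)\neq0$ for some $z\in I^k$. Let $\delta_z$, in the same space, interpolate the indicator of $z$ on $I^k$. Then $R=Q\delta_z/Q(z)$ proves the claim.

Draw $P$ uniformly from $\{P\in\mathcal P:\Sigma(P)=\theta\}$, where $\theta$ is 0 or 1. Fix the random bits of the algorithm and of the simulation. Consider any transcript with fewer than $h^k$ evaluations, made on a set $Y$. The map $P\mapsto P+R$ is a bijection from the polynomials with sum 0 that produce this transcript to those with sum 1 that produce it.

So an algorithm making fewer than $h^k$ calls has the same output distribution for both values of $\theta$. By (4), it cannot have accuracy $\varepsilon$ if $2\varepsilon\le(1-D/q)^k$. It remains to choose parameters.

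For (a), take $h=2$, $k=T$ and $4T\le q<8T$. Then $(1-D/q)^k\ge1/2$. Also $2^b=O(T)$ and $|G|=\mathrm{poly}(T)$. The lower bound is $h^k=2^T$.

For (b), take $k=\ell h$ and let $\ell\to\infty$. The lower bound is $2^{\ell k}$. If $\kappa=\Theta(\ell)$, then $\log|G|=O(\ell h)=o(\ell k)$, so $\log_2s=(1+o(1))k\kappa/T$.

- The choice $\kappa=\lceil\log_2(2kD)\rceil=(2+o(1))\ell$ allows $\varepsilon=1/4$ and gives $s^{T/2-o(1)}$ calls.
- The choice $\kappa=\ell+2$ allows $\varepsilon=2^{-k-1}=s^{-o(1)}$ and gives $s^{T-o(1)}$ calls. ∎

## 5. Improving on certainty equivalence is hard

In Sections 5 and 6, $G$ is the game of Lemma 8 with $k=2$. Thus $\omega=1$ if $\Psi$ is true and $\omega\le1/4$ if $\Psi$ is false.

### 5.1 Proof of Theorem 4

Recall the two policies of [24]. At each stage, the *re-solving policy* replaces future noise by its mean, solves the resulting deterministic program, and applies its first control. The *projection policy* solves the deterministic program once. It then projects each planned control onto the current feasible set.

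**The instance.** The stages are $0,\dots,L$, and the noise is $W_t=\sigma\xi_t$. The value $W_0$ plays no role. The state stores past noise and the inflows of the current layer, so it evolves linearly.

At stage 0 the controller chooses $f\in[0,1]$ and earns $-f/2$. At stage $t\ge1$ it chooses

- flows $u_e\in[0,1]$ for $e\in E_t$;
- purchases $g_v\in[0,1]$ for $v\in V_{t-1}$;
- shortfalls $d_{t,a}\in[0,2]$ for $a=\pm1$.

The constraints are

$$
\mathrm{out}(v)\le\mathrm{in}(v)+g_v,\qquad
d_{t,a}\ge\sum_{e\in E_t:\ \lambda(e)=a}u_e-aW_{j(t)} .
$$

The stage reward is $-2\sum_vg_v-d_{t,+1}-d_{t,-1}$, plus $F_L$ at the last stage. Small positive $u$, with $g=1/2$ and $d=3/2$, is always strictly feasible. This gives relatively complete recourse and Slater's condition.

**The certainty equivalent policies.** With all noise set to zero, $d_{L,+1}+d_{L,-1}\ge F_L$. The total reward is then at most $-f/2-2\sum g_v$. So the relaxation has value 0, and the zero control is its only optimum.

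Suppose the current inflow is zero. Then $F_L\le\sum g_v$, where the sum runs over the remaining stages. For any noise values, the unique optimal continuation is therefore $u=g=0$ and $d_{t,a}=(-aW_{j(t)})_+$. This control is also the coordinatewise least feasible point, so it is the projection of zero. Both policies thus lose $\sigma$ at each stage $t\ge1$ and have value $-L\sigma$.

**The optimum.** For $a=-\xi_{j(t)}$ the constraint gives $d_{t,a}\ge m_t+\sigma$. By (2),

$$F_L\le f+\sum_vg_v-\sum_{v\notin V_L}\big(\mathrm{in}(v)-\mathrm{out}(v)\big)_+ .$$

So the total reward is at most $-L\sigma+f/2-Z$. By Lemma 7, every policy has value at most

$$
-L\sigma+(\omega-\tfrac12)\,\mathbb Ef. \tag{5}
$$

If $\Psi$ is false, the optimal value is therefore $-L\sigma$. If $\Psi$ is true, route $f=\sigma$ along a winning strategy. The shortfall is then $0$ for $a=\xi_{j(t)}$ and $\sigma$ for the other sign. This earns $-L\sigma+\sigma/2$.

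**Efficient policies.** Consider a policy with gap below $\sigma/6$. If $\Psi$ is false, (5) gives $\mathbb Ef/4<\sigma/6$, so $\mathbb Ef<2\sigma/3$. If $\Psi$ is true, it gives $(\sigma-\mathbb Ef)/2<\sigma/6$, so $\mathbb Ef>2\sigma/3$. The first decision, averaged over the two values of $W_0$, therefore decides $\Psi$. A gap of $\mathrm{poly}(s)\sigma^{1+\delta}$ falls below $\sigma/6$ at some $\sigma=1/\mathrm{poly}(s)$. ∎

### 5.2 Proof of Theorem 5

The coins will be the signs of the random fluctuations in large groups of arms.

**The instance.** Let $N=(2L+2)B$, with exactly $B$ pulls per period. There are $B$ *idle arms*, $B$ *travellers*, and $L$ groups of $2B$ *coin arms*. The role of an arm is part of its state, so all arms share one model. The periods are as follows.

1. In the entry period, a pulled traveller earns $-1/2$ and moves to $v_0$. The other travellers die, meaning that they enter an absorbing state with no rewards.
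2. For each $t=1,\dots,L$ there are three phases.
   - *Toss (one period).* Each arm of group $t$ independently takes a uniform sign, whatever its action, and keeps that sign.
   - *Choice ($\lceil\log_2|G|\rceil$ periods).* Each traveller spells the name of an edge by its sequence of actions. It dies unless the edge leaves its current vertex.
   - *Tests (two periods, one for each $a=\pm1$).* In test $a$, a pulled arm of group $j(t)$ with sign $-a$ earns 1. A traveller whose edge has label $a$ dies unless it is pulled. Travellers that survive both tests move to the heads of their edges.
3. In the final period, each surviving traveller earns 1.

Let $H$ be the number of periods. A pulled idle arm earns $\eta=1/(8H)$ in every period that is not a test. All other rewards are zero. The model has size $\mathrm{poly}(|G|)$ and does not depend on $B$. Unneeded pulls can always be given to idle arms.

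**The fluid optimum is unique.** In the fluid program each group splits evenly between the two signs. Every traveller that finishes takes a pull from the coin arms in some test, which cancels its prize. Entry costs $1/2$, so no traveller enters at an optimum. The only optimal action is then to pull the $B$ rewarded coin arms in each test, and the $B$ idle arms in every other period.

**Notation.** Let $n_i$ be the number of arms of group $i$ with sign $+1$. Put $D_i=|n_i-B|$ and $\xi_i=\operatorname{sign}(n_i-B)$, with ties broken by independent fair coins. The $\xi_i$ are independent uniform signs. Define

$$V^0=\eta B(H-2L)+L(2B-\mathbb ED_1).$$

This number is computable in time $\mathrm{poly}(s,N)$.

**Suppose $\Psi$ is false.** Fix any policy. Let $f$ be the number of travellers that enter, and $u_e$ the number that choose $e$ and survive its tests. Let $\mathcal F_t$ be the history through the tests of layer $t$, and $\mathcal F_0$ the history through entry. Then $u$ is an adapted flow with $\mathrm{out}\le\mathrm{in}$, so $Z=\sum_tm_t+f-F_L$.

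In test $a=\xi_{j(t)}$, only $B-D_{j(t)}$ coin arms can earn a reward. In the other test, at most $B-m_t$ pulls are left for coin arms. By Lemma 7, the expected total reward is at most

$$V^0+\mathbb E\Big[-\frac f2+F_L-\sum_tm_t\Big]=V^0+\mathbb E\Big[\frac f2-Z\Big]\le V^0 .$$

**Suppose $\Psi$ is true.** Let $B\ge16L^2$, and send $f=\lfloor\sqrt B/(4L)\rfloor$ travellers along a winning strategy. Their net reward is $f/2$. They displace at most $\eta Hf=f/8$ of the idle reward. In layer $t$ they displace $(f-D_{j(t)})_+$ of the coin reward.

Every point mass of $n_i$ is at most $\binom{2B}B4^{-B}\le B^{-1/2}$. Hence

$$\mathbb E(f-D_i)_+\le B^{-1/2}\sum_{|r|<f}(f-|r|)=f^2/\sqrt B .$$

The optimal total reward is therefore at least

$$V^0+\frac f2-\frac f8-\frac{Lf^2}{\sqrt B}\ \ge\ V^0+\frac f8\ \ge\ V^0+\frac{\sqrt B}{64L}.$$

**Conclusion.** A policy as in the theorem has total gap at most $\mathrm{poly}(s)N^{1/2-\delta}$. For some $B=\mathrm{poly}(s)$ this is below $\sqrt B/(256L)$. Total rewards are bounded by $NH$ in absolute value. So polynomially many simulations estimate the policy's value to within $\sqrt B/(256L)$ with high probability. Comparing the estimate with $V^0+\sqrt B/(128L)$ decides $\Psi$ in BPP. ∎

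## 6. Proof of Theorem 6

To make the system time-invariant, we start a new copy of the game at every time step.

**The instance.** Let $\nu$ be the number of vertices of $G$, and put $\gamma=1/(20\nu L^3)$. The control $u_\tau$ has one coordinate for each edge. The state is

$$x_\tau=(u_{\tau-1},\,w_\tau,w_{\tau-1},\dots,w_{\tau-L+1}).$$

The matrix $A$ only shifts the noise register, so it is nilpotent. Put $y_t(u)=\sum_{e\in E_t}\lambda(e)u_e$ and $\mathrm{in}(v_0)=1$. The cost at time $\tau$ is

$$
\sum_{t=1}^L\Big[\big(\gamma\,y_t(u_\tau)-w_{\tau-t+j(t)}\big)^2+\sum_{v\in V_{t-1}}\big(\mathrm{out}(v;u_\tau)-\mathrm{in}(v;u_{\tau-1})\big)^2\Big].
$$

All coefficients lie in $\{0,\pm1,\pm\gamma\}$.

Assign the $t$-th summand at time $i+t$ to copy $i\ge0$. Fix one copy, and shift time so that its noises are $w_1,\dots,w_L$. Put $\xi_t=\operatorname{sign}w_t$. Let $\mathcal F_t$ be generated by the history up to time $t$ and all the magnitudes $|w_1|,\dots,|w_L|$. Signs and magnitudes are independent, so the controls of the copy form an adapted flow with $f=1$. Define

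$$
S=\sum_{t=1}^L|w_{j(t)}|,\qquad \theta=\min_{i\le L}|w_i|,\qquad
R=\sum_{v\notin V_L}|\mathrm{out}(v)-\mathrm{in}(v)|,\qquad J_0=L-2\gamma L\sqrt{2/\pi}.
$$

Note that $J_0=\mathbb E\big[\sum_tw_{j(t)}^2-2\gamma S\big]$.

**Suppose $\Psi$ is true.** A winning unit flow has $R=0$ and $y_t=\xi_{j(t)}$. Its expected cost is $J_0+\gamma^2L\le J_0+\gamma/(20L)$. Different copies use different control variables, so all can be played this way at once. The long-run average cost then obeys the same bound.

**Suppose $\Psi$ is false.** We have $y_tw_{j(t)}=|w_{j(t)}|(F_t-2m_t)$. Also $F_t\le1+R$ by (2), $\sum_tm_t\ge Z-R$, and $\theta\le S$. Therefore

$$\sum_ty_tw_{j(t)}\le S(1+R)-2\theta(Z-R)\le S+3SR-2\theta Z .$$

By Cauchy–Schwarz, the conservation penalties sum to at least $R^2/\nu$. Expand the squares and use $R^2/\nu-6\gamma SR\ge-9\gamma^2\nu S^2$. The cost of the copy is at least

$$\sum_tw_{j(t)}^2-2\gamma S+4\gamma\theta Z-9\gamma^2\nu S^2 .$$

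A union bound gives $\mathbb P(\theta\le r)\le Lr$, so $\mathbb E\theta\ge1/(2L)$. Since $\theta$ is $\mathcal F_0$-measurable, Lemma 7 gives $\mathbb E[\theta Z]\ge1/(4L)$. Finally, $\mathbb ES^2\le L^2$. Under any policy, every copy therefore has expected cost at least

$$J_0+\frac\gamma L-9\gamma^2\nu L^2=J_0+\frac{11\gamma}{20L}.$$

All cost terms are nonnegative, and times $1,\dots,\tau$ contain $\tau-L+1$ complete copies. So the long-run average cost obeys the same lower bound.

The two cases differ by at least $\gamma/(2L)=1/\mathrm{poly}(|\Psi|)$, and $J_0$ can be computed to much higher accuracy in polynomial time. ∎

## 7. Scope

These are worst-case results, and the state dimension grows with the instance. They are consistent with efficient algorithms in fixed dimension [12, 13, 26]. They are also consistent with the faster rates of [24, 25], which hold for a fixed model under regularity assumptions. They show that convexity, exogenous independent noise, bounded rewards and relatively complete recourse together do not make multistage problems tractable.
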